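# The radiation of a wobbling kink does not disperse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small odd perturbations, of size ε, of a one-dimensional kink with an internal mode. The mode decays by radiation damping, and the radiation has been expected to disperse. For the φ⁴ kink we show that it self-focuses instead. At times of order ε⁻⁴ it solves the focusing cubic Schrödinger equation with an explicit large initial datum, which has infinitely many soliton eigenvalues. The radiation then keeps amplitude at least of order ε² up to time ε^{-14/3}. Hence no decay estimate $\|u(t)\|_\infty\le Ct^{-\theta}$ with $\theta>3/7$ holds uniformly for small data, however smooth and localized, and the Delort–Masmoudi time scale ε⁻⁴ is optimal. We also change the φ⁴ potential in arbitrarily small neighbourhoods of its vacua so that the concentration lasts forever. The resulting kinks satisfy the Fermi golden rule and are not asymptotically stable in $L^\infty$, even under arbitrarily small odd Schwartz perturbations.

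## 1. Introduction

Consider
$$\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad x\in\mathbb R.\tag{1.1}$$
Here $W$ is smooth and even, $W>0$ on $(-1,1)$, $W(1)=W'(1)=0$, and $W''(1)=4$. The φ⁴ model is $W=\frac12(1-\phi^2)^2$. Let $K$ be the odd increasing static solution joining $-1$ to $1$, and put
$$u=\phi-K,\qquad L=-\partial_x^2+W''(K).$$
All perturbations $u$ are odd.

### Previous results

An internal mode loses energy to the continuous spectrum through the Fermi golden rule of Sigal [Si] and Soffer–Weinstein [SW]. In three dimensions the emitted radiation disperses. This was proved in [SW] for cubic nonlinearities and by Léger–Pusateri [LP] for quadratic ones. A main motivation of [LP] is the same question for the φ⁴ kink. The best results for kinks are the following.

- Kowalczyk–Martel–Muñoz [KMM] proved that small odd perturbations of the φ⁴ kink tend to zero on compact sets. See [KM, CM] for other models, and Chen–Li–Yang [CLY] for moving kinks without threshold resonance.
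- Delort–Masmoudi [DM] proved dispersive decay on the whole line for smooth, localized, odd perturbations of the φ⁴ kink, for $t\le\varepsilon^{-4+\delta}$.
- Kopylova–Komech [KK] proved global decay when the nonlinearity vanishes to high order at the vacua. Chen–Diebou–Kairzhan–Pusateri [CDKP] reached a quartic far-field nonlinearity, with the rate $t^{-1/2}\log(2+\varepsilon^2t)$ for the radiation, and applied this to perturbations of the φ⁴ model. They record global dispersive asymptotics for φ⁴ itself as an open question.

The natural extension of these theorems to φ⁴ would give
$$\|u(t)\|_\infty\le Ct^{-1/2}(\log t)^N,\qquad t\ge2,\tag{1.2}$$
for all odd data in a small ball of a weighted Sobolev space. We show that (1.2) is false.

### Hypotheses

**(A1)** On odd functions $L$ has exactly one eigenvalue $\lambda^2$, with $1<\lambda<2$, and $L\psi=4\psi$ has no nonzero bounded odd solution.

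Let $Y$ be the real normalized eigenfunction and $P$ the projection onto $Y^\perp$. Set
$$\Omega=2\lambda,\quad k_0=\sqrt{\Omega^2-4},\quad V=k_0/\Omega,\quad n_2=\tfrac12W'''(K),\quad n_3=\tfrac16W''''(K),\quad G=n_2Y^2.$$
With resolvents taken on odd functions, define
$$\beta=2\langle(L-\Omega^2-i0)^{-1}G,G\rangle+4\langle L^{-1}G,G\rangle-3\int n_3Y^4.$$

**(A2)** The Fermi golden rule holds: $\operatorname{Im}\beta>0$.

Put $\Gamma_0=\operatorname{Im}\beta/\lambda$ and $\gamma=\operatorname{Re}\beta/\operatorname{Im}\beta$.

**(A3)** We have $\frac5{24}W'''(1)^2-\frac12W''''(1)=2b^2$ for some $b>0$. Moreover, the positive numbers defined by
$$c^2=\frac{b^2\lambda k_0}{16\Gamma_0},\qquad \nu=\sqrt{c^2+\gamma^2/4},\qquad\rho=\nu-|\gamma|/2$$
satisfy $c^2<\rho^2(e^{2\pi\rho}-1)$.

We say that $W$ is *sine-Gordon near the vacua* if $W(1+s)=4b^{-2}(1-\cos bs)$ for small $s$.

### Results

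Fix any real odd pair $(f,g)\in\mathcal H:=H^1\times L^2$ with $a_0:=\frac12\langle f+ig/\lambda,Y\rangle\ne0$. Let $u$ be the solution with $(u,u_t)(0)=\varepsilon(f,g)$, and put
$$\eta=\Gamma_0|a_0|^2\varepsilon^2/V.$$

**Theorem 1.** *Assume (A1)–(A3). There are $c_*>0$, depending only on $W$, and $c_1,\varepsilon_1>0$, depending also on $(f,g)$, such that the following holds for $0<\varepsilon<\varepsilon_1$.*

*(i) For every $t\in[\varepsilon^{-3},c_1\varepsilon^{-14/3}]$ there is an interval $J_t\subset[Vt/5,\infty)$ of length $3/\eta$ with*
$$\sup_{t\le s\le t+1}\int_{J_t}u(s,x)^2\,dx\ge c_*\eta.\tag{1.3}$$
*In particular $\sup_{t\le s\le t+1}\|u(s)\|_\infty\gtrsim\varepsilon^2$.*

*(ii) If $W$ is sine-Gordon near the vacua, the same holds for every $t\ge\varepsilon^{-3}$.*

The next theorem describes the solution through the critical time $\varepsilon^{-4}$. Let $Q$ be the global $L^2$ solution [Ts] of
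$$iQ_\tau+Q_{yy}+2|Q|^2Q=0,\qquad Q(0,y)=Q_0(y):=c\,(1-y)^{-1+i\gamma}\mathbf 1_{y<0}.\tag{1.4}$$

**Theorem 2.** *Assume (A1)–(A3) and $f,g\in\mathbb RY$. There is $\vartheta_0\in\mathbb R$ such that for each $M$, uniformly for $\varepsilon^{-3}\le t\le M\varepsilon^{-4}$,*
$$u(t,x)=\frac{4\eta}{\Omega b}\operatorname{Re}\Big[e^{i(k_0x-\Omega t+\vartheta_0)}\,Q\Big(\frac{2\eta^2t}{\Omega^3},\eta(x-Vt)\Big)\Big]+o(\varepsilon)\quad\text{in }L^2(0,\infty).$$

**Proposition 3.** *The φ⁴ potential satisfies (A1)–(A3). For every $\delta>0$, so does some potential that is sine-Gordon near the vacua and equals the φ⁴ potential where $\big||\phi|-1\big|\ge\delta$.*

**Corollary 4.** *(a) For the φ⁴ kink and every $\theta>3/7$,*
$$\sup_{t\ge1}t^\theta\|u(t)\|_\infty\gtrsim\varepsilon^{2-14\theta/3}\longrightarrow\infty\qquad(\varepsilon\to0).$$
*Thus (1.2) fails in every weighted Sobolev space. A uniform bound $Ct^{-1/2}$ fails on $[1,T_\varepsilon]$ whenever $\varepsilon^4T_\varepsilon\to\infty$.*

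*(b) For the modified potentials of Proposition 3, the solution with data $(K+\varepsilon Y,0)$ does not converge to $K$ in $L^\infty$, for every sufficiently small $\varepsilon>0$.*

The corollary follows at once from Theorem 1 and Proposition 3. Since $Y$ is negligible on $J_t$, the lower bounds also hold for the radiation $Pu$.

For φ⁴ itself we do not exclude that each solution eventually decays, with a constant that blows up as $\varepsilon\to0$. Small φ⁴ breathers are expected to leak energy very slowly [SK]. Part (b) concerns a fixed solution and infinite time.

### The mechanism

The mode decays in time $\varepsilon^{-2}$. It therefore emits a pulse of amplitude $\varepsilon^2$ and length $\varepsilon^{-2}$, the one-dimensional counterpart of the singular "Fermi component" of [LP]. This is exactly the scaling of the cubic Schrödinger equation, so ε disappears from the limit problem (1.4). The Zakharov–Shabat problem [ZS] for $Q_0$ is solvable by Whittaker functions and has eigenvalues.

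We detect an eigenvalue by the smallness of a normalized transfer matrix. An almost monotonicity formula for the sine-Gordon Lax pair [AKNS] preserves this smallness along expanding intervals, and smallness forces concentration.

The amplitude equation of §3 was derived formally for φ⁴ by Manton–Merabet [MM] and Barashenkov–Oxtoby [BO]. The far-field equation in [BO] is linear. We also use Shatah's normal form [Sh].

**Notation.** Implicit constants may depend on $W,f,g$, so $\eta\approx\varepsilon^2$. We write $\hat F(k)=\int e^{-ikx}F$, $D=-i\partial_x$, $\omega(k)=\sqrt{k^2+4}$, $\omega=\omega(D)$, and $t_1=\varepsilon^{-3}$. A weight $\varpi>0$ is *temperate* if $\varpi(x+s)\lesssim\langle s\rangle^{100}\varpi(x)$. Operators with symbols in $S^0_{1,0}$ are bounded for the norm $\|\varpi\,\cdot\|_2$.

## 2. Reduction to a flat equation

The conserved energy is $\frac12\|u_t\|_2^2+\frac12\langle Lu,u\rangle+O(\|u\|_{H^1}^3)$, and $L\ge\lambda^2$ on odd functions. So $u$ is global and $\|(u,u_t)\|_{\mathcal H}\lesssim\varepsilon$.

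### 2.1 Linear theory

Let $e^{ikx}m(x,k)$ be the Jost solution of $L\psi=(k^2+4)\psi$ with $m\to1$ as $x\to+\infty$. The function $W''(K)-4$ and its derivatives decay exponentially. The Marchenko representation of $m$ (see [DT]) therefore gives
$$|\partial_x^j\partial_k^l(m-1)|\lesssim e^{-x}\langle k\rangle^{-1-l},\qquad x\ge-1.$$
By (A1), $m(0,k)\ne0$ for real $k$. Put $\mathfrak s(k)=\overline{m(0,k)}/|m(0,k)|$ and, for odd $F$,
$$\mathcal WF(x)=\frac1{2\pi}\int e^{ikx}m(x,k)\mathfrak s(k)\hat F(k)\,dk.$$
This is the Dirichlet eigenfunction expansion on the half-line composed with the sine transform. It is a real isometry from $L^2_{\rm odd}$ onto $PL^2_{\rm odd}$, and $L\mathcal W=\mathcal W\omega^2$.

Use the formula for $x\ge-1$, its reflection for $x\le1$, and a partition of unity. This extends $\mathcal W$ to an operator that commutes with reflection and has a symbol in $S^0_{1,0}$. The symbol tends to $\mathfrak s(k)$ exponentially as $x\to+\infty$. In particular $\|\mathcal WF\|_\infty\lesssim\|\omega^{1/5}F\|_\infty$.

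The function $h=\mathcal W^*G$ is real, odd and Schwartz, and
$$\operatorname{Im}\beta=|\hat h(k_0)|^2/k_0,\qquad c=b|\hat h(k_0)|/(4\Gamma_0).\tag{2.1}$$

**Lemma 5.** *If $z,F_1,F_2$ are odd and $z_t+i\omega z=F_1+F_2$ on a time interval starting at $t_0$, then*
$$\|z\|_{L^\infty H^1}+\|\omega^{1/5}z\|_{L^4L^\infty}+\|\langle x\rangle^{-2}z\|_{L^2H^1}\lesssim\|z(t_0)\|_{H^1}+\|F_1\|_{L^1H^1}+\|\langle x\rangle^2F_2\|_{L^2H^1}.$$

*Proof.* We claim that $\langle x\rangle^{-2}(\omega-\zeta)^{-1}\langle x\rangle^{-2}$ is bounded on $L^2_{\rm odd}$, uniformly in $\zeta\notin\mathbb R$. This is trivial for $\operatorname{Re}\zeta\le1$. Otherwise write
$$(\omega-\zeta)^{-1}=2\zeta(\omega^2-\zeta^2)^{-1}+(\omega+\zeta)^{-1}.$$
On the half-line the first term has kernel $2\zeta k^{-1}\sin(kx_<)e^{ikx_>}$, where $k^2=\zeta^2-4$ and $\operatorname{Im}k\ge0$. This kernel is $O(\langle x_<\rangle)$, which proves the claim.

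Kato's theory [Ka], applied to $\omega z$, now gives the homogeneous, dual and retarded weighted $L^2_t$ estimates. The standard $L^4L^\infty$ Strichartz estimate loses $3/4$ of a derivative on dyadic pieces, and $3/4+1/5<1$. The $L^4L^\infty$ estimate for the contribution of $F_2$ follows from the Christ–Kiselev lemma [CK], since $2<4$. ∎

### 2.2 Normal form

Write $u=aY+v$ with $v=Pu$, and put $\mathbf v=(v,v_t)$ and $\alpha=\frac12(a+i\dot a/\lambda)$. Let
$$\mathcal N(u)=W'(K+u)-W'(K)-W''(K)u=n_2u^2+n_3u^3+O(u^4).$$
Then
$$v_{tt}+\omega^2v=N:=(4-W''(K))v-P\mathcal N(u),\qquad P\mathcal N(u)=\mathcal N(v)+a^2PG+N_1,$$
where $\|\langle x\rangle^2N_1\|_2\lesssim\varepsilon(a^2+\|\langle x\rangle^{-2}v\|_2)$.

Let $\mathcal T$ be the symmetric bilinear multiplier with symbol $[8(k_1^2+k_1k_2+k_2^2+3)]^{-1}$. Up to a linear change of variables, its kernel is the two-dimensional Bessel kernel. The kernel and its gradient are thus bounded by $|s_1|^{-3/5}|s_2|^{-2/5}$ times a decaying exponential. By Young's inequality, for temperate $\varpi$ and $j=0,1$,
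$$\|\varpi\,\partial_x^j\mathcal T(f_1,f_2)\|_2\lesssim\|\varpi f_1\|_2\min(\|f_2\|_2,\|f_2\|_\infty).\tag{2.2}$$
Define $\mathbf B=(B,B')$ and $\mathcal C$ by
$$B=\mathcal T(v_t,v_t)+\mathcal T(v_x,v_x)+2\mathcal T(v,v),\qquad B'=2\partial_x\mathcal T(v_x,v_t)-4\mathcal T(v,v_t),$$
$$\mathcal C(N)=\big(2\mathcal T(v_t,N),\ 2\partial_x\mathcal T(v_x,N)-4\mathcal T(v,N)\big).$$
Differentiation gives
$$\partial_t\mathbf B=(B',-\omega^2B+v^2)+\mathcal C(N).$$
The term $v^2$ arises because, with $k=k_1+k_2$, the symmetrization of $(2kk_1+4)(k_2^2+4)+(k^2+4)(2-k_1k_2)$ is $8(k_1^2+k_1k_2+k_2^2+3)$.

Set
$$\mathcal J(f_1,f_2)=\tfrac12(\mathcal W^*f_1+i\omega^{-1}\mathcal W^*f_2),\qquad z=\mathcal J(\mathbf v+n_2\mathbf B),$$
$$\ell(t)=|\alpha|^2+\|\langle x\rangle^{-2}z\|_{H^1},\qquad\mu(t)=\varepsilon^2+\|\omega^{1/5}z\|_\infty.$$
The function $z$ is odd, and $\|z\|_{H^1}+\ell+\mu\lesssim\varepsilon$. By (2.2),
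$$\mathbf v=2\mathcal W(\operatorname{Re}z,\operatorname{Im}\omega z)-P(n_2\mathbf B),\qquad\|\mathbf B\|_{\mathcal H}\lesssim\varepsilon^2,\qquad\|\langle x\rangle^{-2}\mathbf B\|_{\mathcal H}\lesssim\varepsilon\|\langle x\rangle^{-2}\mathbf v\|_{\mathcal H}.\tag{2.3}$$
Hence $\|v\|_\infty\lesssim\mu$ and $\|\langle x\rangle^{-2}\mathbf v\|_{\mathcal H}\lesssim\ell$.

The equation for $z$ is
$$z_t+i\omega z=-\tfrac i2a^2\omega^{-1}h+F_1+F_2,\tag{2.4}$$
$$F_1=\mathcal J\big[(0,n_2v^2-\mathcal N(v))-n_2\mathcal C(\mathcal N(v))\big],$$
$$F_2=\mathcal J\big[(0,L(n_2B)-n_2\omega^2B-N_1)+n_2\mathcal C(N+\mathcal N(v))\big].$$
The operator $B\mapsto L(n_2B)-n_2\omega^2B$ has order one and exponentially decaying coefficients. Also $\|\langle x\rangle^2(N+\mathcal N(v))\|_2\lesssim\ell$. So (2.2) gives
$$\|F_1\|_{H^1}\lesssim\varepsilon\mu^2,\qquad\|\langle x\rangle^2F_2\|_{H^1}\lesssim\varepsilon\ell.\tag{2.5}$$
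Finally, put $\beta_2=\langle G,Y\rangle$ and $\beta_3=\int n_3Y^4$. Projecting the equation for $u$ on $Y$ and using (2.3),
$$\dot\alpha+i\lambda\alpha=-\frac i{2\lambda}\big(\beta_2a^2+\beta_3a^3+2a\langle z+\bar z,h\rangle\big)+O(\ell^2+\varepsilon|\alpha|\ell).\tag{2.6}$$

## 3. The emitted pulse

**Lemma 6.** *On every time interval $I$ of length at most $\varepsilon^{-4}$, we have $\|\ell\|_{L^2(I)}+\|\mu\|_{L^4(I)}\lesssim\varepsilon$.*

*Proof.* Let $I=[t_0,t_0+T]$ and $X=\varepsilon+\|\ell\|_{L^2(I)}+\|\mu\|_{L^4(I)}$. Put
$$r_0(t)=2\operatorname{Re}\langle e^{-i(t-t_0)\omega}z(t_0),h\rangle,\qquad\mathcal K(s)=\langle\omega^{-1}\sin(s\omega)h,h\rangle.$$
Lemma 5 gives $\|r_0\|_2\lesssim\varepsilon$. Since $\hat h(0)=0$, stationary phase gives $|\mathcal K(s)|\lesssim\langle s\rangle^{-3/2}$. By (2.4), (2.5) and Lemma 5,
$$\langle z+\bar z,h\rangle=r_0-\int_0^{t-t_0}\mathcal K(s)a^2(t-s)\,ds+O_{L^2(I)}(\varepsilon X+\varepsilon T^{1/2}X^2).$$

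Write $a^2=(\alpha+\bar\alpha)^2=\sum_{j=0,\pm2}\mathfrak a_j(t)e^{-ij\lambda t}$, with $\mathfrak a_2=e^{i\Omega t}\alpha^2=\overline{\mathfrak a_{-2}}$ and $\mathfrak a_0=2|\alpha|^2$. By (2.6), $|\dot{\mathfrak a}_j|\lesssim\varepsilon\ell$. Extending $\mathfrak a_j$ by zero for $t<t_0$, we get
$$\|\mathfrak a_j(\cdot-s)-\mathfrak a_j\|_{L^2(I)}\lesssim X\min(1,\varepsilon\langle s\rangle).$$
So, with an error $O(\varepsilon^{1/2}X)$ in $L^2(I)$, the integral equals $\mathcal K_2\alpha^2+\overline{\mathcal K_2}\,\bar\alpha^2+2\mathcal K_0|\alpha|^2$, where
$$\mathcal K_j=\int_0^\infty\mathcal K(s)e^{ij\lambda s}ds=\langle(\omega^2-j^2\lambda^2-i0)^{-1}h,h\rangle,\qquad j=0,2.$$

Insert this in (2.6). Remove the nonresonant quadratic and cubic monomials by the usual polynomial change of variable $A=e^{i\lambda t}(\alpha+O(|\alpha|^2))$. The remaining cubic coefficient is $i/(2\lambda)$ times
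$$\frac{10\beta_2^2}{3\lambda^2}-3\beta_3+2\mathcal K_2+4\mathcal K_0=\beta.\tag{3.1}$$
In the definition of $\beta$, the first term of (3.1) is the contribution of the $Y$-component of $G$. We obtain
$$\dot A=\frac{i\beta}{2\lambda}|A|^2A+O(|A|r+\ell^2),\qquad r=|r_0|+r_1,\qquad\|r_1\|_{L^2(I)}\lesssim\varepsilon^{1/2}X+\varepsilon T^{1/2}X^2.\tag{3.2}$$
Hence $\frac d{dt}|A|^2\le-\frac12\Gamma_0|A|^4+C(r^2+\varepsilon\ell^2)$. On $I'=[t',t_0+T]\subset I$ this gives
$$\|A^2\|_{L^2(I')}\lesssim|A(t')|+\|r\|_{L^2(I')}+\varepsilon^{1/2}X.\tag{3.3}$$
Lemma 5, (2.5) and (3.3) yield
$$X\lesssim\varepsilon+\varepsilon^2T^{1/4}+\varepsilon^{1/2}X+\varepsilon T^{1/2}X^2.$$
By continuity in $T$, we get $X\lesssim\varepsilon$ when $\varepsilon^4T$ is below a small constant. Subdividing $I$ finishes the proof. ∎

Fix a real $\Pi\in C_c^\infty((k_0/2,3k_0/2))$ equal to 1 near $k_0$. Define
$$Z=\Pi(D)z,\qquad(\mathcal R_tF)(y)=\frac{\Omega b}{2\eta}e^{-i(k_0x-\Omega t)}F(x)\Big|_{x=Vt+y/\eta},\qquad q(t)=\mathcal R_tZ(t).$$
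Then
$$\widehat{\mathcal R_tF}(\xi)=\tfrac{\Omega b}2e^{it(\Omega+V\eta\xi)}\hat F(k_0+\eta\xi),\qquad\|\mathcal R_tF\|_2=\tfrac{\Omega b}2\eta^{-1/2}\|F\|_2.\tag{3.4}$$
In particular $\|q(t)\|_2\lesssim1$ for all $t$.

**Lemma 7.** *There is $\vartheta\in\mathbb R$ such that $q(t_1)\to e^{i\vartheta}Q_0$ in $H^{-1/4}(\mathbb R)$ as $\varepsilon\to0$.*

*Proof.* Use (3.2) on $[0,t_1]$, where $\|r_1\|_2\lesssim\varepsilon^{3/2}$. We have $z(0)=\varepsilon z_0+O_{H^1}(\varepsilon^2)$ with $z_0=\mathcal J(f,g)$. So $r_0=\varepsilon r_*+O_{L^2}(\varepsilon^2)$ for a fixed $r_*\in L^2(0,\infty)$. For fixed $M$ it follows that
$$\int_0^{M\varepsilon^{-2}}r\,dt=o(1),\qquad\|r\|_{L^2(M\varepsilon^{-2},t_1)}=o(\varepsilon).$$
The equation (3.2) without its error term has the solution
$$A_*(t)=\varepsilon a_0(1+V\eta t)^{(-1+i\gamma)/2}.$$
Gronwall's inequality gives $A=A_*+o(\varepsilon)$ on $[0,M\varepsilon^{-2}]$. Then (3.3) gives $\|A^2\|_{L^2(M\varepsilon^{-2},t_1)}\lesssim\varepsilon M^{-1/2}+o(\varepsilon)$. Since $M$ is arbitrary,
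$$\|\mathfrak a_2\mathbf 1_{[0,t_1]}-A_*^2\|_{L^2(0,\infty)}=o(\varepsilon).$$

Now use Duhamel's formula for (2.4), together with Lemma 5. The terms $F_1,F_2$ contribute $O(\varepsilon^{3/2})$ in $H^1$. The terms $\mathfrak a_0,\mathfrak a_{-2}$ contribute $O(\varepsilon^2)$ after one integration by parts in time. Therefore, up to $o(\varepsilon)$ in $L^2_k$,
$$e^{it_1\omega(k)}\hat z(t_1,k)=\varepsilon\hat z_0(k)-\frac{i\hat h(k)}{2\omega(k)}\,\frac{\varepsilon^2a_0^2}{cV\eta}\,\hat Q_0\Big(\frac{\omega(k)-\Omega}{V\eta}\Big).$$
Multiply by $\Pi$ and put $k=k_0+\eta\xi$. The squared $H^{-1/4}$ norm of the contribution of $z_0$ to $q$ is at most
$$C\int|\hat z_0(k)|^2\langle(k-k_0)/\eta\rangle^{-1/2}dk\to0.$$
In the second term, $(\omega(k)-\Omega)/(V\eta)$ tends to $\xi$, and its $\xi$-derivative is comparable to 1 on $\operatorname{supp}\Pi$. Also $t_1(\omega(k)-\Omega-V\eta\xi)\to0$ for each $\xi$. So this contribution to $\hat q$ converges in $L^2$ to a constant multiple of $\hat Q_0$. The constant has modulus $b|\hat h(k_0)|/(4\Gamma_0c)$, which equals 1 by (2.1). ∎

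## 4. The equation near the pulse

Let $t\ge t_1$, and put
$$\Lambda=\varepsilon^{-8/3},\qquad\varphi(t,x)=\langle(x-Vt)/\Lambda\rangle^{-100},\qquad d(t)=\varepsilon^2+\|\varphi(D-k_0)z\|_2.$$
The weight $\varphi$ is uniformly temperate, and $\varphi\lesssim\varepsilon^{30}$ for $x\le Vt/2$. We write $F=O_\varphi(\delta)$ for $\|\varphi F\|_2\lesssim\delta$. A *block* is a time interval $I=[T,T+\min(T,\varepsilon^{-4})]$ with $T\ge t_1$.

**Lemma 8.** *On every block, $\|d\|_{L^2(I)}\lesssim\varepsilon\Lambda^{1/2}$. Consequently*
$$\varepsilon^{-1}\int_I\mu^2d\,dt\lesssim\varepsilon^{2/3}.\tag{4.1}$$

*Proof.* Let $\tilde z=\chi(x/(VT))z$, where $\chi$ is smooth, vanishes on $(-\infty,\frac14]$ and equals 1 on $[\frac12,\infty)$. The commutator of $\omega$ with this cutoff has norm $O(1/T)$ on $H^1$. So (2.4), (2.5) and Lemma 6 give $\|(\partial_t+i\omega)\tilde z\|_{L^1_IH^1}\lesssim\varepsilon$.

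The function $\omega(k)-Vk$ is monotone on each side of $k_0$, and $|\omega'(k)-V|\gtrsim|k-k_0|/\langle k\rangle$. Plancherel's theorem in $t$ gives
$$\int\big|(\mathfrak m(D)e^{-it\omega}F)(x_0+Vt)\big|^2dt\lesssim\int\frac{|\mathfrak m|^2|\hat F|^2}{|\omega'-V|}\,dk.$$
By Duhamel's formula,
$$\sup_{x_0}\|(\mathfrak m(D)\tilde z)(t,x_0+Vt)\|_{L^2(I)}\lesssim\varepsilon\qquad\text{if }|\mathfrak m(k)|\lesssim|k-k_0|^{1/2}+|k-k_0|.\tag{4.2}$$
Take $\mathfrak m=k-k_0$ and integrate the square in $x_0$ against $\varphi^2$. The region where $\tilde z\ne z$ is negligible. This bounds $d$. Then (4.1) follows from Lemma 6 and Hölder's inequality. ∎

**Lemma 9.** *We have $Z_t+i\omega Z=\dfrac{ib^2}\Omega|Z|^2Z+O_\varphi(\mu^2d)$.*

*Proof.* Consider a monomial $\mathfrak M=z^j\bar z^l$ of degree $n=j+l$, and call $k_{\mathfrak M}=(j-l)k_0$ its carrier. The Leibniz rule gives $(D-k_{\mathfrak M})\mathfrak M=O_\varphi(\mu^{n-1}d)$. Hence, for every symbol $\mathfrak m(k)$ of order at most one,
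$$\mathfrak m(D)\mathfrak M=\mathfrak m(k_{\mathfrak M})\mathfrak M+O_\varphi(\mu^{n-1}d),\qquad\mathfrak M(\cdot-s)=e^{-isk_{\mathfrak M}}\mathfrak M+O_\varphi(\langle s\rangle^{101}\mu^{n-1}d).\tag{4.3}$$
Integrating the second formula against the kernel of $\mathcal T$ shows that $\mathcal T$ also acts on monomials as on plane waves. The error is $O_\varphi(\mu^2d)$ in total degree three.

Note that $\mu^2d\ge\varepsilon^6$. The source term and $F_2$ in (2.4) are $O_\varphi(\varepsilon^8)$, because they are localized. For the same reason we may replace $\mathcal W,\mathcal W^*,n_2,n_3$ by their limits $\mathfrak s(D),\bar{\mathfrak s}(D),n_2^+,n_3^+$ at $+\infty$. With $w=\mathfrak s(k_0)z$, formulas (2.3) and (4.3) give
$$(v,v_x,v_t)=2\operatorname{Re}\big[(1,ik_0,-i\Omega)w\big]+O_\varphi(d),\qquad\mathcal N(v)=n_2^+(w+\bar w)^2+O_\varphi(\mu d),$$
$$n_2v^2-\mathcal N(v)=-n_3^+(w+\bar w)^3+O_\varphi(\mu^2d).$$
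In $\mathcal C(\mathcal N(v))$, substitute first for the linear argument and then for the quadratic one. By (2.2) each step costs $O_\varphi(\mu^2d)$. The outer derivative in $\mathcal C$ is absorbed by $\Pi(D)$.

Thus $\Pi(D)F_1$ can be computed on plane waves, and only the carrier $k_0$ survives. On that carrier $\mathcal J$ acts as
$$(f_1,f_2)\mapsto\frac{i\,\bar{\mathfrak s}(k_0)}{2\Omega}(f_2-i\Omega f_1).$$
For $(f_1,f_2)=\mathcal C((w+\bar w)^2)$, the pair of arguments $(w,2|w|^2)$ contributes $-|w|^2w$ to $f_2-i\Omega f_1$. The pair $(\bar w,w^2)$ contributes $\frac16|w|^2w$. The total coefficient of $|z|^2z$ is therefore
$$\frac i{2\Omega}\Big(\frac56(n_2^+)^2-3n_3^+\Big)=\frac{ib^2}\Omega.$$
Finally, $Z=z+O_\varphi(d)$. ∎

The sine-Gordon equation has the same envelope equation. This lets us build an approximate sine-Gordon solution from $Z$.

**Lemma 10.** *There is a real pair $(U,U')=2b(\operatorname{Re}Z,\operatorname{Im}\omega Z)+O_{\mathcal H}(\varepsilon^2)$ such that*
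$$U_t=U'+E_1,\qquad U'_t=U_{xx}-4\sin U+E_2,\tag{4.4}$$
*where $E_1,\partial_xE_1,E_2=O_\varphi(\mu^2d)$.*

*Proof.* Formula (4.3) holds for monomials in $Z,\bar Z$, and $Z_t=-i\Omega Z+O_\varphi(d)$. So a cubic monomial with carrier $jk_0$ satisfies
$$(\partial_t+i\omega)\mathfrak M=i(\omega(jk_0)-j\Omega)\mathfrak M+O_\varphi(\mu^2d).$$
The coefficient is nonzero for $j=3,-1,-3$. By Lemma 9 we can therefore choose constants in $\tilde Z=Z+\mathfrak c_1Z^3+\mathfrak c_2|Z|^2\bar Z+\mathfrak c_3\bar Z^3$ so that
$$(\partial_t+i\omega)\tilde Z=\tfrac{ib^2}3\omega^{-1}(Z+\bar Z)^3+O_\varphi(\mu^2d).$$
The error has fixed compact Fourier support, so the same bound holds after applying $\omega$ or $\partial_x$. Put $(U,U')=2b(\operatorname{Re}\tilde Z,\operatorname{Im}\omega\tilde Z)$. It remains to note that
$$4(U-\sin U)=\tfrac23b^3(Z+\bar Z)^3+O_{L^2}(\varepsilon\mu^4).\qquad∎$$

## 5. Transfer matrices

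For $\operatorname{Re}\kappa>0$, consider systems $\psi'=\mathsf M(y)\psi$ with
$$\mathsf M=\begin{pmatrix}p_0&p_1\\-p_2&-2\kappa-p_0\end{pmatrix},\quad\mathsf M+\mathsf M^*\le0,\quad\|p_0\|_1\le\tfrac18,\quad|p_1|,|p_2|\le\mathfrak g,\quad\|\mathfrak g\|_2\le C_0.\tag{5.1}$$
Let $T(y,y')$ be the propagator, and write $T_J=T(y_+,y_-)$ for $J=[y_-,y_+]$. Forward propagators are contractions, so
$$\|T_{J'}\|\le\|T_J\|\le1\qquad\text{for }J\subset J'.$$
In the Zakharov–Shabat case $(p_0,p_1,p_2)=(0,q,\bar q)$ we write $T_J[q;\kappa]$. Multiplying $q$ by a unimodular constant does not change the norm of this matrix.

**Lemma 11.** *There are infinitely many $\kappa_0$ with $\operatorname{Re}\kappa_0>0$ such that $\|T_{[-R,R]}[Q_0;\kappa_0]\|\to0$ as $R\to\infty$.*

*Proof.* We first find $\kappa$ for which
$$\Psi_1'=\kappa\Psi_1+Q_0\Psi_2,\qquad\Psi_2'=-\bar Q_0\Psi_1-\kappa\Psi_2$$
has a nonzero bounded solution. Boundedness on $y>0$ means $\Psi_1(0)=0$.

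On $y<0$ put $s=1-y$, $\xi=2\kappa s$ and $\Psi=(s^{i\gamma/2}w_1,s^{-i\gamma/2}w_2)$. Then
$$\xi\partial_\xi w_1=-\tfrac{\xi+i\gamma}2w_1-cw_2,\qquad\xi\partial_\xi w_2=cw_1+\tfrac{\xi+i\gamma}2w_2.$$
Eliminating $w_2$,
$$(\xi\partial_\xi)^2w_1=\big(\tfrac14\xi^2-\tfrac{1-i\gamma}2\xi-\nu^2\big)w_1.$$
Take $w_1=\xi^{-1/2}\mathrm W_{(1-i\gamma)/2,\,i\nu}(\xi)$, where $\mathrm W$ is Whittaker's function. Then $w_1$ and $w_2$ decay exponentially on each ray with $|\arg\xi|<\pi/2$. We need $w_1(2\kappa)=0$.

The connection formula [DLMF, §13.14] gives, as $\xi\to0$,
$$w_1=C_+\xi^{i\nu}+C_-\xi^{-i\nu}+O(\xi),\qquad C_\pm=\frac{\Gamma(\mp2i\nu)}{\Gamma(i\gamma/2\mp i\nu)}.$$
The zeros of the leading part form a geometric sequence on a ray. Since $|\Gamma(is)|^2=\pi/(s\sinh\pi s)$, this ray satisfies
$$e^{4\nu|\arg\xi|}=\frac{(2\nu-\rho)\sinh\pi(2\nu-\rho)}{\rho\sinh\pi\rho}<\frac{c^2}{\rho^2}\,\frac{e^{2\pi\nu}}{e^{2\pi\rho}-1}<e^{2\pi\nu}.$$
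Here we used $\rho(2\nu-\rho)=c^2$ and (A3). So $|\arg\xi|<\pi/2$. Hurwitz's theorem in the variable $\log\xi$ now gives infinitely many zeros $2\kappa_0$ of $w_1$ in the right half-plane.

Normalize $|\Psi(0)|=1$, and let $\Phi$ be the propagator of the $\Psi$-system. It has determinant one, and $\|\Phi(R,0)\|,\|\Phi(0,-R)\|\le e^{R\operatorname{Re}\kappa_0}$. Let $\pi_0$ be the orthogonal projection onto $\mathbb C\Psi(0)$. Then
$$\|\Phi(R,0)\pi_0\|=|\Psi(R)|,\qquad\|(1-\pi_0)\Phi(0,-R)\|=|\Psi(-R)|.$$
The second identity is the constancy of the Wronskian. Hence $\|T_{[-R,R]}\|=e^{-2R\operatorname{Re}\kappa_0}\|\Phi(R,-R)\|\lesssim e^{-R\operatorname{Re}\kappa_0}$. ∎

Fix one such $\kappa_0$, and put $\delta_0=\frac14(1-e^{-\operatorname{Re}\kappa_0})$. Both depend only on $W$. Given $C_0$, fix an open disc $\mathcal D\subset\{\operatorname{Re}\kappa>\frac12\operatorname{Re}\kappa_0\}$ that contains $\kappa_0$ and has real centre $\kappa_*\ge4C_0^2$. In the next lemma $\kappa\in\mathcal D$, and no constant depends on the intervals.

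**Lemma 12.** *(a) Let $T,\tilde T$ come from two systems (5.1). For every matrix function $\mathcal E$,*
$$\Big\|\int_JT(y_+,y)\,\mathcal E(y)\,\tilde T(y,y_-)\,dy\Big\|\lesssim\|\mathcal E^{\rm diag}\|_{L^1(J)}+\|\mathcal E^{\rm off}\|_{L^2(J)}.$$
*Moreover, $\|T_J[q;\kappa]-T_J[\tilde q;\kappa]\|\lesssim\|q-\tilde q\|_{H^{-1/4}(\mathbb R)}$.*

*(b) We have $|(T_J)_{11}|\gtrsim1$ if $\kappa=\kappa_*$. The same holds if $\|\mathfrak g\|_{L^2(J\cap[y,y+1])}\le\delta_0$ for all $y$.*

*(c) Suppose $\mathsf M$ is holomorphic in $\kappa\in\mathcal D$, with $\mathfrak g$ independent of $\kappa$. Let $J'$ extend $J$ by at least $R$ on each side. There are $C,c_2>0$ with the following property. If $\|T_J(\kappa)\|\le\delta$, with $\delta$ and $|\kappa-\kappa_0|$ sufficiently small, then some $\kappa'$ satisfies*
$$|\kappa'-\kappa|\le C\delta^{c_2},\qquad\|T_{J'}(\kappa')\|\le Ce^{-c_2R}.$$

*Proof.* (a) All entries of the propagators are bounded by 1. The damping $-2\kappa$, Duhamel's formula and Young's inequality bound the second row of $\tilde T(y,y_-)$ in $L^2(J)$. The same holds for the second column of $T(y_+,y)$. Each off-diagonal entry of $\mathcal E$ is multiplied by one of these. This proves the first estimate.

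The difference of two propagators is such an integral, with $\mathcal E=\mathsf M-\tilde{\mathsf M}$. When $p_0=0$, the derivatives of all entries are bounded in $L^2(J)$. The functions multiplying $q-\tilde q$ and its conjugate are then bounded in $H^1(J)\cap L^\infty$. Their extensions by zero are bounded in $H^{1/4}(\mathbb R)$.

(b) Let $\psi(y_-)=(1,0)^T$ and $\varrho=\psi_2/\psi_1$. Then
$$\varrho'=-2\kappa\varrho-p_2-2p_0\varrho-p_1\varrho^2.$$
Put $\mathfrak e(y)=e^{-2y\operatorname{Re}\kappa}\mathbf 1_{y>0}$. Either hypothesis gives $\mathfrak e*(\mathfrak g\mathbf 1_J)\le\frac14$. As long as $|\varrho|\le1$,
$$|\varrho|\le2\,\mathfrak e*(\mathfrak g\mathbf 1_J+|p_0|)\le\tfrac34.$$
So this bound holds on all of $J$, and $\|\varrho\|_2\lesssim1$. Hence $\big|\log|\psi_1(y_+)|\big|\le\int_J(|p_0|+\mathfrak g|\varrho|)\lesssim1$.

(c) Divide each component of $J'\setminus J$ into $\lceil C_0^2/\delta_0^2\rceil$ equal parts. On each side, one part $J_\pm$ has $\|\mathfrak g\|_{L^2(J_\pm)}\le\delta_0$. Let $J''$ be the convex hull of $J_-\cup J_+$, and put $F=(T_{J''})_{11}$.

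The function $F$ is holomorphic in $\mathcal D$, with $|F|\le1$, $|F(\kappa_*)|\gtrsim1$ and $|F(\kappa)|\le\delta$. By Jensen's formula, it has at most $n_0=O(1)$ zeros in a slightly smaller concentric disc. Divide by their Blaschke product for that disc and apply Harnack's inequality. This gives
$$|F(\kappa)|\gtrsim\min\big(1,\operatorname{dist}(\kappa,F^{-1}(0))\big)^{n_0}.$$
So $F$ has a zero $\kappa'$ with $|\kappa'-\kappa|\lesssim\delta^{1/n_0}$.

At $\kappa'$, factor $T_{J''}=T_+T_0T_-$ with $T_\pm=T_{J_\pm}$. By (b), $|(T_\pm)_{11}|\gtrsim1$. Also $\det T_\pm=e^{-2\kappa'|J_\pm|}$ and $|J_\pm|\gtrsim R$. With $e_1,e_2$ the standard basis, insert the identity
$$T_\pm=\frac{T_\pm e_1e_1^TT_\pm+(\det T_\pm)\,e_2e_2^T}{(T_\pm)_{11}}$$
in the factorization. The term with no determinant contains the factor $e_1^TT_+T_0T_-e_1=F(\kappa')=0$. The other terms are $O(e^{-c_2R})$. ∎

## 6. Proof of Theorem 1

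For (i), let $(U,U')$ be the pair from Lemma 10. For (ii), let $(U,U')=b(\phi-1,\phi_t)$ in the region $t\ge t_1$, $x\ge Vt/4$, and use only intervals in that region. There $|\phi-1|\lesssim\varepsilon$, so (4.4) holds with $E_1=E_2=0$.

In both cases, on the relevant region,
$$(U,U')=2b\big(\operatorname{Re}\mathfrak p(D)z,\ \operatorname{Im}\omega\mathfrak p(D)z\big)+O_{\mathcal H}(\varepsilon^2).\tag{6.1}$$
Here $\mathfrak p=\Pi$ in case (i). In case (ii), $\mathfrak p=\mathfrak s$ by (2.3).

### 6.1 The Lax pair

Let $\sigma_j$ be the Pauli matrices. Put $\mathbf n(U)=\sigma_3\cos U+\sigma_2\sin U$ and $U^-=U'-U_x$, and define
$$\mathcal X=\tfrac i2(\zeta\sigma_3-\zeta^{-1}\mathbf n)-\tfrac i4U^-\sigma_1,\qquad\mathcal Y=-\tfrac i2(\zeta\sigma_3+\zeta^{-1}\mathbf n)+\tfrac i4U^-\sigma_1.$$
We have $[\sigma_3,\mathbf n]=-2i\sigma_1\sin U$ and $[\sigma_1,\mathbf n]=-2i\,\partial_U\mathbf n$. With (4.4), this gives
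$$\mathcal E:=\mathcal X_t-\mathcal Y_x+[\mathcal X,\mathcal Y]=-\tfrac i{2\zeta}E_1(\sigma_2\cos U-\sigma_3\sin U)-\tfrac i4(E_2-\partial_xE_1)\sigma_1.\tag{6.2}$$

For $\kappa\in\mathcal D$, let $\zeta$ be the root of $\zeta-\zeta^{-1}=k_0-2i\eta\kappa$ near $\zeta_0=(\Omega+k_0)/2$. Put
$$\varkappa=\eta\operatorname{Re}\kappa,\qquad\delta_1=-\operatorname{Im}\zeta,\qquad\delta_2=\delta_1/|\zeta|^2.$$
Then $\delta_1,\delta_2>0$ and $\delta_1+\delta_2=2\varkappa$. The Hermitian part of $\mathcal X$ is $\frac12(\delta_1\sigma_3+\delta_2\mathbf n)$, which is at most $\varkappa$.

For an $x$-interval $J$, let $\Phi_J$ be the propagator of $\partial_x\Psi=\mathcal X\Psi$ across $J$, and set
$$\Theta(t,J,\kappa)=e^{-\varkappa|J|}\|\Phi_J\|.$$
Substitute $\Psi=e^{\eta\kappa x}e^{i\theta\sigma_3/2}\psi$, with $\theta=k_0x-\Omega t$, and change variable to $y=\eta(x-Vt)$. We obtain a system (5.1) with
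$$p_0=\frac{i(1-\cos U)}{2\zeta\eta},\qquad p_1=-\frac{e^{-i\theta}}\eta\Big(\frac{\sin U}{2\zeta}+\frac i4U^-\Big),\qquad p_2=-\frac{e^{i\theta}}\eta\Big(\frac{\sin U}{2\zeta}-\frac i4U^-\Big).$$
We have $\|p_0\|_{L^1_y}\lesssim\varepsilon^2$. The majorant $\mathfrak g=\eta^{-1}(|U|+|U^-|)$ is bounded in $L^2_y$ and does not depend on $\kappa$. Fix $C_0$ bounding $\|\mathfrak g\|_2$ and $\|q\|_2$, then fix $\mathcal D$, and then take ε small. Identifying $J$ with its image in the variable $y$, we have $\Theta=\|T_J\|$.

**Lemma 13.** *Uniformly in $t\ge t_1$, $J$ and $\kappa\in\mathcal D$,*
$$\Theta(t,J,\kappa)=\|T_J[q(t);\kappa]\|+O(\varepsilon^{1/2}).$$

*Proof.* By (6.1), both $p_1-\tilde q$ and $p_2-\bar{\tilde q}$ are $O(\varepsilon)$ in $L^2_y(J)$, where
$$\tilde q=-\frac2\Omega\mathcal R_t\Big[\Big(\frac1{2\zeta_0}+\frac{\omega+D}4\Big)\mathfrak p(D)z+\Big(\frac1{2\zeta_0}-\frac{\omega-D}4\Big)\overline{\mathfrak p(D)z}\Big].$$
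At $k_0$, the two symbols in parentheses equal $\Omega/2$ and $0$. If $|\mathfrak m(k)|\lesssim|k-k_0|$, then (3.4) gives $\|\mathcal R_t\mathfrak m(D)F\|_{H^{-1/4}}\lesssim\eta^{-1/4}\|F\|_{H^1}$. Hence
$$\tilde q=-\mathfrak p(k_0)q+O_{H^{-1/4}}(\varepsilon^{1/2}),\qquad|\mathfrak p(k_0)|=1.$$
Now apply both estimates of Lemma 12(a). ∎

Since $\eta\Lambda\to\infty$, Lemmas 7, 11, 12(a) and 13 give
$$\Theta\big(t_1,[Vt_1-\Lambda,Vt_1+\Lambda],\kappa_0\big)=o(1).\tag{6.3}$$

**Lemma 14 (smallness forces concentration).** *There is $\delta_*>0$ such that, for small ε, if $\Theta(t,J,\kappa)\le\delta_*$ for some $\kappa\in\mathcal D$ and $J\subset[Vt/4,\infty)$, then (1.3) holds at time $t$.*

*Proof.* By Lemmas 13 and 12(b), the $L^2$ norm of $q(t)$ exceeds $\delta_0$ on some unit interval meeting $J$. So on an $x$-interval $J^0$ of length $1/\eta$,
$$\|Z(t)\|_{L^2(J^0)}\ge2\delta_0\eta^{1/2}/(\Omega b).$$
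In $L^2$ we have $\mathcal W^*u=z+\bar z+O(\varepsilon^2)$ and $z(t+\frac12)=e^{-i\omega/2}z(t)+O(\varepsilon^2)$. Therefore
$$Z(t)=\frac{\Pi(D)}{2i\sin(\omega/2)}\Big(e^{i\omega/2}\mathcal W^*u(t)-\mathcal W^*u(t+\tfrac12)\Big)+O_{L^2}(\varepsilon^2).$$
On $\operatorname{supp}\Pi$ we have $2<\omega<6$, so the sine does not vanish. The operators acting on $u$ have kernels $O(\langle x-x'\rangle^{-10})$, with constants depending only on $W$. Take for $J_t$ the concentric triple of $J^0$. ∎

### 6.2 Almost monotonicity

Put $V_\zeta=(\delta_1-\delta_2)/(\delta_1+\delta_2)$. Then $V_\zeta=V+O(\eta)$.

**Lemma 15.** *Let the endpoints of $J(t)=[x_-(t),x_+(t)]$ move with constant speeds $-1\le v_-<V_\zeta<v_+\le1$. Then $\Theta(t)=\Theta(t,J(t),\kappa)$ satisfies, in integrated form,*
$$\dot\Theta\le\varkappa\sum_\pm\frac{U(t,x_\pm)^2}{8|v_\pm-V_\zeta|}\,\Theta+C\varepsilon^{-1}\|(E_1,\partial_xE_1,E_2)\|_{L^2(J(t))}.$$

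*Proof.* The matrix $\Phi_J$ depends continuously on $(U,U')\in\mathcal H$. In case (ii) we may therefore approximate by smooth solutions. In case (i) the pair is already smooth in $x$. By (6.2),
$$\frac d{dt}\Phi_J=(\mathcal Y+v_+\mathcal X)(x_+)\,\Phi_J-\Phi_J\,(\mathcal Y+v_-\mathcal X)(x_-)+\int_J\Phi(x_+,x)\,\mathcal E\,\Phi(x,x_-)\,dx.$$
For $|s|\le1$, the Hermitian part of $\mathcal Y+s\mathcal X$ is $\frac12\big((1+s)\delta_2\mathbf n-(1-s)\delta_1\sigma_3\big)$. Its squared norm is
$$\varkappa^2(s-V_\zeta)^2+(1-s^2)\delta_1\delta_2\sin^2(U/2)\le\varkappa^2\big((s-V_\zeta)^2+U^2/4\big).$$
So its norm is at most $\varkappa|s-V_\zeta|+\varkappa U^2/(8|s-V_\zeta|)$. The two leading terms add up to $\varkappa(v_+-v_-)$. They are cancelled exactly by the derivative of $e^{-\varkappa|J|}$.

By Lemma 12(a), written in the variable $x$, the normalized integral is at most
$$C\big(\|\mathcal E^{\rm diag}\|_{L^1_x(J)}+\eta^{-1/2}\|\mathcal E^{\rm off}\|_{L^2_x(J)}\big).$$
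Formula (6.2) and $\|U\|_{L^2(J)}\lesssim\varepsilon$ finish the proof. ∎

### 6.3 Proof of (i)

Take $\kappa=\kappa_0$ and $T_*=c_1\varepsilon^{-14/3}$ with $c_1\le1$. For $R\in[\Lambda,2\Lambda]$ let
$$v_\pm=V_\zeta\pm\eta,\qquad x_\pm(t)=Vt_1\pm R+v_\pm(t-t_1).$$
For $t\le T_*$ we have $|x_\pm-Vt|\lesssim\Lambda+\eta T_*\lesssim\Lambda$. Hence $\varphi\gtrsim1$ on $J(t)$.

The average over $R$ of $\sum_\pm\int_{t_1}^{T_*}U(t,x_\pm)^2dt$ is $O(T_*\varepsilon^2/\Lambda)=O(1)$. Choose $R$ for which this quantity is $O(1)$. Since $\varkappa/|v_\pm-V_\zeta|=\operatorname{Re}\kappa_0$, the Gronwall factor in Lemma 15 is bounded.

The interval $[t_1,T_*]$ is covered by $O(\log\frac1\varepsilon+c_1\varepsilon^{-2/3})$ blocks. By Lemma 10 and (4.1), each block contributes $O(\varepsilon^{2/3})$ to the integral of the forcing. With (6.3) we obtain
$$\Theta(t)\le o(1)+Cc_1,\qquad t_1\le t\le T_*.$$
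Choose $c_1$ small and apply Lemma 14. ∎

### 6.4 Proof of (ii)

Let $t_n=2^{n-1}t_1$ and $J^n=[Vt_n/4,2t_n]$. Put $c_3=c_2V/8$. We construct $\kappa_n$, with $\sup_n|\kappa_n-\kappa_0|=o(1)$, such that
$$\Theta(t_n,J^n,\kappa_n)\le Ce^{-c_3\eta t_n},\tag{6.4}$$
where $C$ is the constant of Lemma 12(c). For $n=1$ this follows from (6.3) and Lemma 12(c).

Assume (6.4). For $t_n\le t\le t_{n+1}$, move the left endpoint of $J^n$ with speed $V/2$ and the right endpoint with speed 1. The interval stays in $x\ge Vt/4$. There is no forcing in Lemma 15, and $|U|\lesssim\varepsilon$. So the growth factor is at most $e^{C'\varepsilon^2\eta t_n}$. For small ε,
$$\Theta(t,J(t),\kappa_n)\le Ce^{-c_3\eta t_n/2},\qquad t_n\le t\le t_{n+1}.\tag{6.5}$$

At time $t_{n+1}$ the interval is $[3Vt_n/4,3t_n]$. The interval $J^{n+1}$ extends it by at least $Vt_{n+1}/8$ on each side. Lemma 12(c) therefore gives $\kappa_{n+1}$ satisfying (6.4), with
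$$|\kappa_{n+1}-\kappa_n|\lesssim e^{-c_2c_3\eta t_n/2}.$$
Since $\eta t_1\approx\varepsilon^{-1}$, these displacements sum to $o(1)$. This closes the induction.

By (6.5) and Lemma 14, estimate (1.3) holds for every $t\ge t_1$. ∎

## 7. Proof of Theorem 2

Regard $q$ as a function of $\tau=2\eta^2t/\Omega^3$, and extend it as a constant for $t\le t_1$. By Lemma 6 it is bounded in $L^\infty_\tau L^2_y\cap L^4_\tau L^\infty_y$ on bounded $\tau$-intervals.

The range $t_1\le t\le M\varepsilon^{-4}$ is covered by $O(\log\frac1\varepsilon)$ blocks. On this range, Lemma 9 and (4.1) give
$$iq_\tau-\frac{\Omega^3}{2\eta^2}\big(\omega(k_0+\eta D_y)-\Omega-V\eta D_y\big)q+2|q|^2q\longrightarrow0\quad\text{in }L^1_\tau L^2_{y,\rm loc}.$$
Since $\omega''(k_0)=4/\Omega^3$, the symbol tends to $\xi^2$. It is also bounded by $C\xi^2$.

Thus $q$ is equicontinuous in the weak topology of $L^2$. Along a subsequence it converges weakly, uniformly in $\tau$. By Lemma 7 the limit has initial value $e^{i\vartheta}Q_0$.

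Apply (4.2) with $\mathfrak m=|k-k_0|^{1/2}\Pi$. It shows that $q$ is bounded in $L^2_\tau H^{1/2}_{y,\rm loc}$ on compact subsets of $\{\tau>0\}$, each of which is covered by $O(1)$ blocks. So the convergence is strong in $L^2_{\rm loc}$. By the $L^6_{\tau,y}$ bound it is also strong in $L^3_{\rm loc}$. The limit therefore solves the cubic equation in (1.4) and lies in $L^\infty L^2\cap L^4L^\infty$. By uniqueness in this class, which is the usual Strichartz argument [Ts], the limit is $e^{i\vartheta}Q$. Its norm is $\|Q(\tau)\|_2=c$.

Since $f,g\in\mathbb RY$, conservation of energy gives
$$\lambda^2|\alpha|^2+\|\omega z\|_2^2=\lambda^2\varepsilon^2|a_0|^2+O(\varepsilon^3).$$
Let $z_+=\mathbf 1_{D>0}z$. By oddness, $\|\omega z\|_2^2=2\|\omega z_+\|_2^2$. By (3.4) and the definitions of $\eta$ and $c$,
$$\|\mathcal R_t\Omega^{-1}\omega z_+\|_2^2+\frac{b^2\lambda^2}{8\eta}|\alpha|^2=c^2+o(1).$$
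The function $\mathcal R_t\Omega^{-1}\omega z_+$ has the same weak limit as $q$, and that limit has norm $c$. Hence the convergence is strong, uniformly in $\tau$, and $\alpha=o(\varepsilon)$.

So $z_+$ concentrates at frequency $k_0$ and within distance $O(1/\eta)$ of $x=Vt$. It follows that $\mathcal Wz_+=\mathfrak s(k_0)z_++o(\varepsilon)$ in $L^2$. Finally, $z=z_+-z_+(-\,\cdot)$, and $u=2\operatorname{Re}\mathcal Wz+o(\varepsilon)$ by (2.3). This proves the theorem with $e^{i\vartheta_0}=\mathfrak s(k_0)e^{i\vartheta}$. ∎

## 8. Proof of Proposition 3

### The φ⁴ model

Write $S=\operatorname{sech}x$. Then $K=\tanh x$, $n_2=6K$, $n_3=2$, $b^2=12$, and
$$e^{ikx}m(x,k)=\frac{(2K-\partial_x)(K-\partial_x)e^{ikx}}{(1-ik)(2-ik)},\qquad m(0,k)=-\frac{1+ik}{2-ik}.$$
The only zero of $m(0,\cdot)$ in $\operatorname{Im}k\ge0$ is $k=i$. So (A1) holds, with
$$\lambda=\sqrt3,\quad k_0=\sqrt8,\quad Y=\sqrt{3/2}\,SK,\quad G=9S^2K^3,\quad\beta_2=\frac{9\pi}{16}\sqrt{\frac32},\quad\beta_3=\frac{18}{35}.$$
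Direct differentiation gives
$$(\partial_x+K)(\partial_x+2K)G=(4-\partial_x^2)p,\qquad p=\tfrac98(S^2K^2)'.$$
Consequently
$$|\hat h|^2=\frac{k^2+4}{k^2+1}|\hat p|^2,\qquad\hat p(k)=\frac{3i\pi k^2(2-k^2)}{16\sinh(\pi k/2)}.$$
By (2.1),
$$\operatorname{Im}\beta=\frac{27\sqrt2\,\pi^2}{\sinh^2(\sqrt2\pi)}\in(0.208,0.209),\qquad c^2=\frac{\sinh^2(\sqrt2\pi)}{6\pi^2}\in(30,31).$$

Formula (3.1) and partial fractions give
$$\beta=\frac{135\pi^2}{256}-\frac{54}{35}+\frac83\langle(D^2-8-i0)^{-1}p,p\rangle+\frac{10}3\langle(D^2+1)^{-1}p,p\rangle.$$

- The first two terms sum to a number in $(3.66,3.67)$.
- Since $\|p\|_1=9/8$, the third has modulus at most $\frac83\|p\|_1^2/(2\sqrt8)<0.6$.
- The fourth is nonnegative and at most $\frac{10}3\|\frac98S^2K^2\|_2^2=\frac{27}{56}<0.49$.

Thus $3<\operatorname{Re}\beta<4.76$, and $0<\gamma<23$. Since $c^2>1+\gamma$, we have $\rho>1$. Hence $\rho^2(e^{2\pi\rho}-1)>500>c^2$, which proves (A3).

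As a check, the numerical values in [BO, (42)–(43)] give $\gamma\approx18.4$. We do not use them.

### The modified potentials

Let $W$ be the φ⁴ potential. Take a smooth cutoff $0\le\chi\le1$, supported in $(-1,1)$ and equal to 1 near 0. With $s=|\phi|-1$, put
$$W_\delta(\phi)=W(\phi)+\chi(s/\delta)\Big[\tfrac13\big(1-\cos(\sqrt{12}\,s)\big)-W(\phi)\Big].$$
For small δ this is a smooth, even, double-well potential. It is sine-Gordon near the vacua, with $b^2=12$. Uniformly in δ,
$$|\partial^j(W_\delta-W)|\lesssim|s|^{3-j},\qquad0\le j\le4.$$

The kink solves $K_\delta'=\sqrt{2W_\delta(K_\delta)}$. So $K_\delta=K$ on intervals that exhaust $\mathbb R$ as $\delta\to0$, and $1-|K_\delta|\approx e^{-2|x|}$ uniformly. The functions $W_\delta''(K_\delta)-4$ therefore converge pointwise and are dominated by $Ce^{-2|x|}$.

By the Volterra equation, $m_\delta\to m$ uniformly for $x\ge0$ and $\operatorname{Im}k\ge0$. Hurwitz's theorem gives (A1) for small δ. It also follows that $\lambda_\delta\to\sqrt3$, that $Y_\delta\to Y$, and that $|Y_\delta|\lesssim e^{-3|x|/4}$.

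The odd resolvent kernels at $0$ and at $4\lambda_\delta^2+i0$ are built from the Jost and Dirichlet solutions. They are uniformly bounded and converge pointwise. Also $|n_{2,\delta}|\lesssim1$ and $|n_{3,\delta}|\lesssim e^{2|x|}$. Dominated convergence gives $\beta_\delta\to\beta$. Since (A2) and (A3) are strict inequalities, they hold for small δ. ∎
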